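\documentclass[leqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\Q{{\bf Q}}
\def\N{{\bf N}}
\def\X{{\bf X}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\sm{{\mathsf m}}
\def\d{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{\bf Critical branching random walks on $\mathbb Z^2$: limit law of the maximal occupation and critical chaos of super-Brownian motion}
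\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V_n$ be the largest number of particles on one site in generation $n$ of a critical branching random walk on $\Z^2$ with lazy simple random walk jumps. The offspring law has variance $\sigma^2$ and an exponential moment. Lalley and Zheng [Ann.~Probab.~39 (2011), 327--368] showed that, given survival, $V_n$ lies between the orders $\log n$ and $(\log n)^2$. We prove that, given survival,
\[
\frac{16\pi}{5\sigma^2}\,\frac{V_n}{\log n}-\log n+\Big(2-2\log\frac43\Big)\log\log n
\]
converges in law to a randomly shifted Gumbel variable. The shift is the logarithm of the total mass of a critical multiplicative chaos, which we construct from planar super-Brownian motion. This measure also gives the limiting position of the most occupied sites, and it directs the Cox cluster process to which the whole extremal process converges.

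\medskip
\noindent\textit{Keywords: Branching random walk, super-Brownian motion, extremal process, critical multiplicative chaos.}
\end{abstract}

\section{Introduction: background, motivation and main results}

\subsection{Critical branching random walk and its most occupied sites}

One particle sits at the origin of $\Z^2$ at time $0$. At each time step, every particle is replaced by a random number of children, with law $\mu$. Each child then makes a jump with law $\nu$, the uniform law on the five points of $\Z^2$ of norm at most $1$. All these choices are independent. We write $S_u$ for the position of a particle $u$, $Z_n(x)$ for the number of particles of generation $n$ at $x$, $Z_n$ for the size of generation $n$, and $(\cF_n)$ for the natural filtration. We always assume that
\begin{equation}\label{hyp}
\sum_k k\mu(k)=1,\qquad \sigma^2:=\sum_k k^2\mu(k)-1>0,\qquad \sum_k e^{\delta k}\mu(k)<\infty\ \text{ for some }\delta>0.
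\end{equation}
By the theorems of Kolmogorov and Yaglom, this critical branching random walk (CBRW) satisfies $\P(Z_n\ge1)\sim2/(\sigma^2n)$, and $Z_n/n$ has an exponential limit law given $Z_n\ge1$.

We study how generation $n$ is shared among the sites. Set
\[
V_n:=\max_{x\in\Z^2}Z_n(x),\qquad \alpha:=\frac{5\sigma^2}{16\pi}.
\]
Conditionally on survival, the following is known.
\begin{itemize}
\item \emph{Typical sites.} Lalley and Zheng \cite{LZ11} found that the site of a typical particle carries of order $\log n$ particles. Bai, Chen and Lin \cite{BCL26} recently proved that this number, divided by $\alpha\log n$, converges to a Gamma law. They also obtained the asymptotics of $\P(Z_n(x)\ge1)$ and an exponential limit for $Z_n(x)/(\alpha\log n)$ given $Z_n(x)\ge1$, uniformly for $\|x\|=O(\sqrt n)$.
\item \emph{The maximum.} By Theorems 3 and 4 of \cite{LZ11}, $V_n$ is of order $\log n$ in dimensions $d\ge3$. In the plane these theorems give only $c\log n\le V_n\le C(\log n)^2$ with high probability. This gap is still recorded as open in \cite{BCL26}.
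\end{itemize}

The plane is special because every spatial scale contributes to $Z_n(x)$. On a logarithmic scale, the local density of a planar critical branching system evolves like a Feller diffusion; see Klenke \cite{Kle97} and Winter \cite{Win02}. Thus $\sqrt{Z_n(\cdot)}$ should behave like a logarithmically correlated field, and finding $V_n$ is the counterpart of the Erd\H os--Taylor problem on the most visited site of a planar random walk.

For that problem, the first order is due to Dembo, Peres, Rosen and Zeitouni \cite{DPRZ01}. In the Brownian setting, Rosen \cite{Ros23} proved tightness and Jego \cite{Jeg21} constructed the critical chaos. Limit laws for the maximal local time are known on regular trees \cite{Abe18,BL21,AB25}, and limit laws for planar cover times were obtained recently \cite{LS26,DRZ26,Zho26}. For critical branching Brownian motion, Berestycki, Hutchcroft and Jego \cite{BHJ23} studied the thick points of the total occupation measure in dimension four. These works concern occupation accumulated over time, which can be explored through nested regions of space. A single generation of the CBRW offers no such spatial Markov property, and we will explore it in time instead.

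\subsection{Main results}

Let $P_t$ be the $t$-th convolution power of $\nu$, and let $p_t(x):=\frac{5}{4\pi t}\exp(-\frac{5\|x\|^2}{4t})$. The scaling limit of
\[
\X^n_t:=\frac1n\sum_{x}Z_{\lfloor nt\rfloor}(x)\,\delta_{x/\sqrt n}
\]
is the super-Brownian motion $(\X_t)$ with transition densities $p_t$ and branching mechanism $\sigma^2u^2/2$. We denote by $\N$ its canonical measure from the origin, so that $\N(\X_t\ne0)=2/(\sigma^2t)$, and we write $\N_t:=\N(\,\cdot\mid\X_t\neq0)$. Put
\[
b:=2\log\frac43,\qquad \kappa_j:=j+b\log j,\qquad g_s(y):=\frac{y}{s^{3/2}}\,e^{-y^2/(2s)}.
\]
For integers $j\ge1$, define a finite random measure on $\R^2$ by
\begin{equation}\label{defD}
\cD_j(\mathrm dx):=\Psi_j\bigg(\frac{\X_{1-e^{-j}}*p_{e^{-j}}(x)}{\alpha\kappa_j^2}\bigg)\d x,
\qquad \Psi_j(w):=(e^{\kappa_jw}-1)\,g_{2/\kappa_j}\big((1-w)^+\big).
\end{equation}

\begin{theorem}\label{thm:chaos}
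Under $\N_1$, the measures $\cD_j$ converge in probability, for the weak topology, to a random measure $\cD$. Almost surely, $0<\cD(\R^2)<\infty$.
\end{theorem}

If $\rho=\kappa_j\sqrt w$ and $\kappa_j-\rho$ is positive and of order $\sqrt j$, then $\Psi_j(w)\sim\sqrt{j/2}\,(\kappa_j-\rho)e^{2\rho-\kappa_j}$. This is the shape of a derivative martingale \cite{LS87,DRSV14,Jeg21} for the square root of the local density. For this reason we call $\cD$ the critical chaos of super-Brownian motion at time $1$.

Our main result is the limit law of $V_n$.

\begin{theorem}\label{thm:max}
Assume \eqref{hyp}. There is a constant $c_*\in(0,\infty)$ such that, for every $y\in\R$,
\[
\lim_{n\to\infty}\P\Big(\frac{V_n}{\alpha\log n}\le\log n-(2-b)\log\log n+y\,\Big|\,Z_n\ge1\Big)
=\N_1\big[\exp\big(-c_*\cD(\R^2)e^{-y}\big)\big].
\]
\end{theorem}

In particular $V_n/(\log n)^2\to\alpha$ in conditional probability, and the fluctuations of $V_n$ are of order $\log n$. The coefficient $2$ of $\log\log n$ is the one found for local times on trees \cite{BL21}. The extra coefficient $b$ comes from the shape of the heat kernel, through Lemma \ref{lem:flow} below.

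The last theorem describes all the sites whose occupation is within $O(\log n)$ of the maximum. Let
\[
h_n(x):=\frac{Z_n(x)}{\alpha\log n}-\log n+(2-b)\log\log n,\qquad
\cE_n:=\sum_{x\in\Z^2}\delta_{(x/\sqrt n,\,h_n(x))}.
\]

\begin{theorem}\label{thm:ext}
Assume \eqref{hyp}. There is a point process $\mathcal C$ on $(-\infty,0]$, with an atom at $0$, for which the following holds. Given $\X$, let $(x_i,y_i)_i$ be a Poisson process of intensity $c_*\cD(\mathrm dx)\otimes e^{-y}\mathrm dy$, and let $(\mathcal C_i)_i$ be independent copies of $\mathcal C$. Then, under $\P(\,\cdot\mid Z_n\ge1)$,
\[
(\X^n_1,\cE_n)\xrightarrow[n\to\infty]{\mathrm{(d)}}\Big(\X_1,\ \sum_i\sum_{y\in\mathcal C_i}\delta_{(x_i,\,y_i+y)}\Big),
\]
for the weak topology in the first coordinate and the vague topology in the second. Moreover, if $x_n^*$ is any site with $Z_n(x_n^*)=V_n$, then $x_n^*/\sqrt n$ converges jointly to a point with conditional law $\cD/\cD(\R^2)$ given $\X$.
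\end{theorem}

The constant $c_*$ and the law of $\mathcal C$ are obtained as limits, and we have no closed formula for them.

Let us describe the proof. We observe the CBRW when about $ne^{-j}$ generations remain, for $j\le\log n$. For each site $x$ we tilt the law by an exponential of $Z_n(x)$. The parameter is tuned so that the associated nonlinear heat equation blows up after a time of order $n$. Lalley and Zheng used the same equation, with a smaller parameter, for their upper bound. Under the tilted law, the normalized density at $x$ is close to a martingale in $j$ with a known variance. It is neither Gaussian nor Markovian, but three arguments make up for this.

First, Lindeberg's replacement method bounds a ballot probability in terms of a small multiple of the same quantity, which gives a sharp ballot estimate. Second, a discrete Sobolev inequality turns this estimate at one site into a barrier that holds at all sites. Third, the Efron--Stein inequality shows that the analogue of the derivative martingale is almost constant across all intermediate scales. Pairs of sites then have to be considered only in a bounded number of final generations, where the central limit theorem applies.

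The general plan, based on barriers and a derivative martingale, goes back to Bramson \cite{Bra78}, Lalley and Sellke \cite{LS87} and A\"id\'ekon \cite{Aid13}. The idea of obtaining the constant by comparing a coarse and a fine cut-off is taken from Bramson, Ding and Zeitouni \cite{BDZ16}. We identify the clusters through a theorem of Maillard \cite{Mai13}.

Section \ref{sec:prel} sets up the change of measure, and Section \ref{sec:ballot} proves the ballot estimate and the barrier. Section \ref{sec:chaos} constructs $\cD$ and bounds $V_n$ from below. Section \ref{sec:last} treats the final generations, and Section \ref{sec:end} completes the proofs. Two analytic lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prel}

Unless stated otherwise, the constants $c,C$ and those implied by $O(\cdot)$ and $\asymp$ depend only on $\mu$.

\subsection{Random walk estimates and the scaling limit}

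Let $\nabla_1,\nabla_2$ be the forward differences on $\Z^2$, and let $\nabla^p$ be any product of $p$ of them. We measure functions against the envelope
\[
K_t(x):=\frac1{t+1}\exp\Big(-\frac{\|x\|}{\sqrt{t+1}}\Big).
\]
The local limit theorem \cite[Theorem 2.1.1]{LL10} gives $P_t(x)=p_t(x)+O(t^{-2})$ uniformly in $x$, and $P_t(x)\ge c/(t+1)$ for $\|x\|\le\sqrt t$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:rw}
For $p\in\{0,1,2\}$ we have $|\nabla^pP_t|\le C(t+1)^{-p/2}K_t$. If $0\le s\le t$ and $|\phi|\le K_s$, then $|P_{t-s}*\phi|\le CK_t$. If moreover $\sum_x\phi(x)=0$, then
\[
|P_{t-s}*\phi|\le C\Big(\frac{s+1}{t+1}\Big)^{1/2}K_t.
\]
\end{lemma}

We use two known facts about the CBRW. By Lalley and Shao \cite[Theorem 1 and Remark 3]{LS15}, applied to each coordinate,
\begin{equation}\label{LS}
\P\big(\max_u\|S_u\|\ge R\big)\le C/R^2,\qquad R>0.
\end{equation}
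By Watanabe's theorem (see \cite[Chapter II]{Per02}), the sum of $n$ independent copies of $\X^n$ converges in Skorokhod space to the continuous process $\X$ started from $\delta_0$. Set
\[
\P^*:=\P(\,\cdot\mid Z_{\lfloor n/2\rfloor}\ge1).
\]
Taking logarithms of Laplace functionals and using Kolmogorov's estimate, we see that whenever $s_i^n\to s_i\in(1/2,1]$ for $i\le p$,
\begin{equation}\label{inv}
(\X^n_{s_i^n})_{i\le p}\ \text{ under }\P^*\ \xrightarrow[n\to\infty]{\mathrm{(d)}}\ (\X_{s_i})_{i\le p}\ \text{ under }\N_{1/2}.
\end{equation}
We work under $\P^*$, because it leaves the dynamics after time $n/2$ unchanged.

\subsection{Exponential martingales and the change of measure}

For $m_0>0$, let
\[
v_t(x):=\E\big[(1+m_0)^{Z_t(x)}\big]-1,\qquad m_t:=\sum_xv_t(x),\qquad q(t):=\frac1{\alpha m_t}.
\]
Then $v_0=m_0P_0$ and $v_{t+1}=\psi(P_1*v_t)$, where
\[
\psi(v):=\sum_k\mu(k)(1+v)^k-1=v+\frac{\sigma^2}2v^2+O(v^3)\qquad\text{as }v\to0.
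\]
Since $\psi(v)\ge v$, the sequence $q(t)$ is nonincreasing. Put
\[
F(q):=q-b\log q,\qquad c_0:=\lim_{t\to\infty}\Big(\frac{\sigma^2}{2\alpha}\sum_{s=1}^tP_{2s}(0)-\log t\Big).
\]

\begin{lemma}\label{lem:flow}
There is $q_*<\infty$ such that, for all $m_0$ and $t$ with $q(t)\ge q_*$,
\begin{align}
|v_t-m_tP_t|&\le Cm_t^2K_t,\label{flow1}\\
q(t)-q(t+1)&=\frac{\sigma^2}{2\alpha}P_{2t+2}(0)\big(1+O(1/q(t))\big),\label{flow2}\\
F(q(t))&=F(q(0))-c_0-\log(t+1)+O\Big(\frac1{q(t)}+\frac1{t+1}\Big).\label{flow3}
\end{align}
\end{lemma}

This lemma is also proved in the Appendix. From now on $n$ is large, $L:=\log n$, $J:=\lfloor L\rfloor$, and $m_0$ is chosen so that $q(0)$ is the large solution of $F(q(0))=L+c_0$. Define the scales
\[
\bar t_j:=\lfloor n^{1-j/J}\rfloor,\qquad t_j:=\bar t_j-1,\qquad q_j:=q(t_j),\qquad \tau_j:=2/q_j,\qquad \cG_j:=\cF_{n-t_j}.
\]
Thus $\bar t_j\asymp ne^{-j}$ and $t_J=0$. The decrements \eqref{flow2} are bounded, so \eqref{flow3} provides a constant $k_0$ such that $q(t)\ge q_*$ for all $t\le t_{k_0}$. After increasing $k_0$, we have for $j\ge k_0$
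\begin{equation}\label{qj}
j\le q_j=\kappa_j+O(1),\qquad c\le q_{j+1}-q_j=1+O(1/j+1/\bar t_j).
\end{equation}
In particular $\tau_i-\tau_j\asymp(j-i)/(ij)$ for $i<j$. For fixed $j\ge k_0$ and fixed $i\ge0$, the lemma also gives, as $n\to\infty$,
\begin{equation}\label{ends}
\begin{gathered}
\limsup_n|q_j-\kappa_j|\le\frac{C\log j}j,\\
t_{J-i}\to T_i:=\lfloor e^i\rfloor-1,\qquad q_J-q_{J-i}\to\omega_i:=\frac{\sigma^2}{2\alpha}\sum_{s=1}^{T_i}P_{2s}(0).
\end{gathered}
\end{equation}
Note that $\omega_i-\omega_{i-1}=1+O(e^{-i})$.

For a function $\phi$ on $\Z^2$, write $\av\phi_j(x):=\sum_{x'}Z_{n-t_j}(x')\phi(x-x')$. Our basic random fields are
\[
M_j:=\av{P_{t_j}}_j,\qquad H_j:=\av{\log(1+v_{t_j})}_j,\qquad W_j:=\frac{M_j}{\alpha q_j^2},\qquad Y_j:=a_n-W_j,
\]
where $a_n:=(L-2\log L)/q_J$. Both $M_j(x)$ and $e^{H_j(x)}$ are $(\cG_j)$-martingales. The field $Y_j$ measures how far the local density lies below its extremal value. Since $q_J=L+b\log L+c_0+o(1)$, its last value satisfies
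\begin{equation}\label{eta}
\eta(x):=-q_JY_J(x)=(1+o(1))\,h_n(x)-c_0+o(1),
\end{equation}
with deterministic errors that do not depend on $x$. It is therefore enough to study $\eta$.

We call \emph{fluctuation of order $j$} any field $X=\av\phi_j$ such that $\phi$ is deterministic, $\sum_x\phi(x)=0$ and $|\phi|\le CK_{t_j}/j$. By \eqref{flow1}, there is such a field $X$ for which
\begin{equation}\label{HW}
H_j-q_jW_j=\frac Xj+O\Big(\frac{\av{K_{t_j}}_j}{j^2\bar t_j}\Big)=O\Big(\frac{\av{K_{t_j}}_j}{j^2}\Big).
\end{equation}
By the lower bound on $P_t$, each disc of radius $\sqrt{t_j}$ holds at most $Cj^2\bar t_j\max W_j$ particles of generation $n-t_j$. Consequently,
\begin{equation}\label{dens}
\av{K_{t_j}}_j\le\bar t_j^{\,-1/2}\av{K_{t_j}^{1/2}}_j\le Cj^2\max_xW_j(x).
\end{equation}

We now introduce a barrier. Fix $\eps:=1/200$. The integer $k$ will be large, and $n$ will be large in terms of $k$. For $k\le j\le J$, set
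\[
d_j:=\min(j,\,J-j+k),\qquad\beta_j:=d_j^{\eps}/j,\qquad
\zeta:=\inf\big\{j\in[k,J]:\min_xY_j(x)<-\beta_j\big\},
\]
with $\inf\varnothing=\infty$. On $\{\zeta>j\}$ we have $W_j\le2$, hence $\av{K_{t_j}}_j\le Cj^2$ and $H_j=q_jW_j+O(1)$. We also have
\begin{equation}\label{line}
|\beta_{j+1}-\beta_j|\le\frac{Cd_j^{\eps-1}}{j},\qquad 0\le1-a_n\le Cd_j^{\eps-1},\qquad a_nq_j=j-2\log j+O(\log d_j).
\end{equation}
The last two estimates hold because $a_n=1-(2+b)\frac{\log J}J+O(\frac1J)$ and $\log j-\frac jJ\log J=O(\log d_j)$.

A configuration of generation $n-t_k$ is \emph{admissible} if it has at most $kn$ particles, all within distance $k\sqrt n$ of the origin, and if
\[
\sum_x\big(e^{H_k(x)}-1\big)\le k^2n,\qquad\min_xY_k(x)\ge-\beta_k.
\]

\begin{lemma}\label{lem:adm}
We have $\lim_{k\to\infty}\liminf_{n\to\infty}\P^*(\text{generation $n-t_k$ is admissible})=1$.
\end{lemma}

\begin{proof}
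The first two conditions follow from Markov's inequality and \eqref{LS}. The process $\frac1n\sum_x(e^{H_j(x)}-1)$ is a nonnegative martingale. At $j=k_0$ it is at most $Cze^{Cz}$, where $z=Z_{n-t_{k_0}}/n$ is tight under $\P^*$. This gives the third condition.

The fourth condition follows from the third. Let $\overline W=\max W_k$. Lemma \ref{lem:rw} and \eqref{dens} give $|\nabla W_k|\le C\overline W\,\bar t_k^{\,-1/2}$. By \eqref{HW}, we get $H_k\ge(q_k-C)\overline W$ on a disc of radius $\bar t_k^{\,1/2}/k$. Hence $(q_k-C)\overline W\le\log(1+Ck^4e^k)$, and so $\overline W\le1+C(\log k)/k\le a_n+\beta_k$.
\end{proof}

Let $\P^\circ$ be the law of the CBRW started at time $n-t_k$ from an admissible configuration. All estimates under $\P^\circ$ will be uniform in this configuration. For $x\in\Z^2$, define $\Q_x$ by
\[
\frac{\mathrm d\Q_x}{\mathrm d\P^\circ}\Big|_{\cG_j}=e^{H_j(x)-H_k(x)},\qquad k\le j\le J.
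\]
When $x$ is fixed, we drop it from $\Q_x$ and from the fields. We write $\Q[\,\cdot\,]$ for the expectation under $\Q$, and $\E_j$, $\Q_j$ for the conditional expectations given $\cG_j$ under $\P^\circ$ and $\Q$.

Finally, let $\Lambda:=\{x\in\Z^2:\|x\|\le3k\sqrt n\}$, so that
\begin{equation}\label{mass}
\frac1n\sum_{x\in\Lambda}e^{H_k(x)}\le Ck^2.
\end{equation}
Let $\Omega_0$ be the event that, from time $n-t_k$ on, every generation has at most $k^2n$ particles, all within distance $2k\sqrt n$ of the origin. Doob's inequality and \eqref{LS} give $\P^\circ(\Omega_0^c)\le C/k$. On $\Omega_0$, Lemma \ref{lem:rw} shows that for $k\le j\le J$,
\begin{equation}\label{out}
\max_{x\notin\Lambda}M_j(x)\le\frac12,\qquad\frac1n\sum_{x\notin\Lambda}M_j(x)\le\exp(-e^{j/2}).
\end{equation}
In particular, generation $n$ lies in $\Lambda$.

\section{A ballot estimate and the barrier}\label{sec:ballot}

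\subsection{Passing from one scale to the next}

Fix $x\in\Z^2$. The first lemma says that under $\Q$ the increments of $Y_j$ have nearly the mean and variance of a Brownian motion run for a time $\tau_j-\tau_{j+1}$.

\begin{lemma}\label{lem:step}
Let $k\le j<J$. The following estimates hold on $\{\zeta>j\}$.
\begin{enumerate}
\item If $|\phi|\le CK_{t_{j+1}}/j$ and $\Delta=\av\phi_{j+1}-\E_j\av\phi_{j+1}$, then $\Q_j[e^{|\Delta|}]\le C$. Moreover,
\begin{equation}\label{expmom}
\E_j\big[e^{2(H_{j+1}-H_j)}\big]\le C,\qquad\Q_j\big[e^{j|Y_{j+1}-Y_j|}\big]\le C.
\end{equation}
\item There is a fluctuation $X_j$ of order $j$ such that, with $\cR_j:=d_j^{\eps-1}+1/\bar t_j+|X_j|/j$,
\begin{align*}
\Q_j[Y_{j+1}-Y_j]&=O(\cR_j/j),\\
\Q_j[(Y_{j+1}-Y_j)^2]&=\tau_j-\tau_{j+1}+O\big((\cR_j+|Y_j|)/j^2\big).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $t=t_j$ and $t'=t_{j+1}$. For a particle $u$ of generation $n-t$, let $U_u=U_u(x)$ be the sum of $K_{t'}(x-S_{u'})$ over its descendants $u'$ in generation $n-t'$. Then $\E_j[e^{\delta U_u}]-1=\phi_{t-t'}(x-S_u)$, where
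\[
\phi_0=e^{\delta K_{t'}}-1\le2\delta K_{t'},\qquad\phi_{s+1}=\psi(P_1*\phi_s).
\]
Recall that $t+1\le C(t'+1)$. If $\delta$ is a small constant, induction on $s\le t-t'$ gives
\[
\phi_s\le\Big(1+\frac{C\delta}{t'+1}\Big)^sP_s*\phi_0\le2P_s*\phi_0.
\]
By Lemma \ref{lem:rw} and \eqref{dens}, it follows that
\begin{equation}\label{U}
\E_j\big[e^{\delta U_u}-1\big]\le CK_t(x-S_u),\qquad\sum_uK_t(x-S_u)\le Cj^2.
\end{equation}

The variable $\av\phi_{j+1}$ is a sum of conditionally independent terms bounded by $CU_u/j$. Using \eqref{U} and the inequality $\log\E e^\xi-\E\xi\le\E[\xi^2e^{|\xi|}]$, we get $\E_j[e^{2|\Delta|}]\le C$. Take $\phi=\log(1+v_{t'})$. Jensen's inequality gives $\E_jH_{j+1}\le H_j$, so the first bound in \eqref{expmom} follows. The Cauchy--Schwarz inequality then gives $\Q_j[e^{|\Delta|}]\le C$ for general $\phi$. The second bound in \eqref{expmom} is a special case, since
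\[
Y_j-Y_{j+1}=\frac{M_{j+1}-M_j}{\alpha q_{j+1}^2}+O(1/j).
\]

For the second part, let $\xi_u$ and $\xi_u'$ be the contributions of the descendants of $u$ to $M_{j+1}$ and $H_{j+1}$. We have $\xi_u\le CU_u$ and $\xi'_u=\xi_u/(\alpha q_{j+1})+O(U_u/j^2)$. Under $\Q_j$ the families remain independent, and that of $u$ is tilted by $e^{\xi'_u}/\E_je^{\xi'_u}$. The denominator is $1+O(1/(j\bar t_j))$. Put $\Sigma:=\sum_u\E_j\xi_u^2$. Expanding the exponential and using \eqref{U}, we find
\begin{equation}\label{meanvar}
\Q_j[M_{j+1}]=M_j+\frac{\Sigma}{\alpha q_{j+1}}+O\Big(1+\frac j{\bar t_j}\Big),\qquad
\Var_{\Q_j}(M_{j+1})=\Sigma+O\Big(j+\frac{j^2}{\bar t_j}\Big).
\end{equation}
Now $\Sigma=\av{\chi_t}_j$, where $\chi_{t'}=P_{t'}^2$ and $\chi_s=P_1*\chi_{s-1}+\sigma^2P_s^2$ for $s>t'$. We have $\chi_t\le CK_t$ by \eqref{U}, and the total mass of $\chi_t$ is
\[
\bar\chi=P_{2t'}(0)+\sigma^2\sum_{s=t'+1}^tP_{2s}(0)=2\alpha+O(1/J+1/\bar t_j).
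\]
With the fluctuation $X_j:=\av{\chi_t-\bar\chi P_t}_j/j$, this gives $\Sigma=2\alpha M_j+O(j^2\cR_j)$. By \eqref{qj},
\[
\Big(1+\frac2{q_{j+1}}\Big)\frac{q_j^2}{q_{j+1}^2}=1+O(\cR_j/j),\qquad\tau_j-\tau_{j+1}=\frac2{q_j^2}+O(\cR_j/j^2).
\]
Hence \eqref{meanvar} becomes $\Q_j[W_{j+1}]=W_j+O(\cR_j/j)$ and $\Var_{\Q_j}(W_{j+1})=2W_j/q_j^2+O(\cR_j/j^2)$. To conclude, note that $\cR_j\le C$ and that $W_j=1+O(|Y_j|+d_j^{\eps-1})$.
\end{proof}

\subsection{The ballot estimate}

Define the finite number
\[
A^*=A^*(x):=\sup\big\{y^{-2}\,\Q(\zeta>j,\ Y_j\le y):\ k\le j\le J,\ y\ge\beta_j\big\}.
\]
We will bound all errors in terms of $A^*$ and then deduce a bound on $A^*$ itself. Summing over layers of width $\rho$ gives
\begin{equation}\label{layer}
\Q\big[e^{-Y_j^+/\rho};\,\zeta>j\big]\le CA^*\rho^2,\qquad\rho\ge\beta_j.
\end{equation}
Fluctuations remain of order one even on these rare events.

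\begin{lemma}\label{lem:fluct}
If $X$ is a fluctuation of order $j\in[k,J]$ and $\rho\ge\beta_j$, then
\[
\Q\big[(1+X^2)e^{-Y_j^+/\rho};\,\zeta\ge j\big]\le CA^*\rho^2\big(1+k^2e^{-(j-k)}\big).
\]
\end{lemma}

\begin{proof}
For $j=k$, use \eqref{layer} and $|X|\le Ck$. Let $j>k$ and $X=\av\phi_j$. We have $\E_iX=\av{P_{t_i-t_j}*\phi}_i$, and Lemma \ref{lem:rw} bounds this kernel by $Ce^{-(j-i)/2}K_{t_i}/j$. Therefore
\[
X=\E_kX+\sum_{i=k}^{j-1}e^{-(j-i)/2}\Delta_i,\qquad|\E_kX|\le Cke^{-(j-k)/2},
\]
where $\Q_i[e^{|\Delta_i|}]\le C$ on $\{\zeta>i\}$. Put $\rho_i:=4(j-i)^2\rho$. This is at least $\rho$, $\beta_i$ and $2(j-i)/i$. Applying \eqref{expmom} and Jensen's inequality at each of the $j-i$ steps, we get
\[
\Q_i\big[e^{2|Y_j-Y_i|/\rho_i};\,\zeta\ge j\big]\le C.
\]
Since $e^{-Y_j^+/\rho}\le e^{-Y_i^+/\rho_i}e^{|Y_j-Y_i|/\rho_i}$, the conditional Cauchy--Schwarz inequality and \eqref{layer} yield
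\[
\Q\big[(1+\Delta_i^2)e^{-Y_j^+/\rho};\,\zeta\ge j\big]\le CA^*(j-i)^4\rho^2.
\]
The lemma follows because $X^2\le2(\E_kX)^2+C\sum_ie^{-(j-i)/2}\Delta_i^2$.
\end{proof}

Let $\varpi$ be a symmetric probability measure on an interval $[-w,w]$, and let $G_s:=g_s*\varpi$. This function is odd, it solves $\partial_sG=\frac12\partial_y^2G$, and
\begin{equation}\label{Gbd}
|\partial_y^pG_s(y)|\le Cs^{-1-p/2}\exp\Big(-\frac{|y|}{\sqrt s+w}\Big),\qquad0\le p\le4.
\end{equation}

\begin{lemma}\label{lem:taylor}
Let $k\le i<J$, $s'\ge4/i^2$, $s=s'+\tau_i-\tau_{i+1}$ and $\rho\ge\max(\sqrt s+w,\beta_i)$. Let $\lambda,\lambda'$ be numbers with $|\lambda|\le C\rho$ and $|\lambda'-\lambda|\le Cd_i^{\eps-1}/i$. Put $N:=i^2s$ and $\iota_i:=e^{-(i-k)/2}+e^{-(J-i)}$. Then
\[
\Q\Big[\big|\Q_i[G_{s'}(Y_{i+1}+\lambda')]-G_s(Y_i+\lambda)\big|;\,\zeta>i\Big]
\le CA^*\frac{\rho^2}s\Big(\frac{d_i^{\eps-1}+\iota_i}{N^{1/2}}+\frac\rho N+\frac1{N^{3/2}}\Big).
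\]
\end{lemma}

\begin{proof}
The increment $Y_{i+1}+\lambda'-Y_i-\lambda$ satisfies the same estimates as $Y_{i+1}-Y_i$ in Lemma \ref{lem:step}. Expand $G_{s'}$ to second order around $Y_i+\lambda$. Since $\rho\ge2/i$, the remainder is controlled by \eqref{expmom} and \eqref{Gbd}. Expand $G_s$ to first order in time around $s'$, noting that $s\asymp s'$. The two terms $\frac12(\tau_i-\tau_{i+1})\partial_y^2G_{s'}$ cancel. On $\{\zeta>i\}$, the absolute value is thus at most
\[
\frac Cs\,e^{-|Y_i|/\rho}\Big(\frac{\cR_i}{N^{1/2}}+\frac{|Y_i|}N+\frac1{N^{3/2}}\Big).
\]
Now integrate using \eqref{layer}. For the term containing $X_i$, Lemma \ref{lem:fluct} and the Cauchy--Schwarz inequality give $\Q[|X_i|e^{-|Y_i|/\rho};\zeta>i]\le CA^*\rho^2(1+ke^{-(i-k)/2})$.
\end{proof}

\begin{proposition}\label{prop:ballot}
For large $k$ we have $A^*(x)\le CA(x)$, where $A(x):=(Y_k(x)+2\beta_k)^{-2}\le k^2$.
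\end{proposition}

\begin{proof}
Fix $j\in[k,J]$ and $y\ge\beta_j$. For $k\le i\le j$, let
\[
s_i:=y^2+\tau_i-\tau_j,\qquad\lambda_i:=y+2\beta_i,\qquad\Gamma_i:=g_{s_i}(Y_i+\lambda_i).
\]
Since $g_s(z)\le C/z^2$ for $z>0$, we have $\Gamma_k\le CA(x)$. On $\{\zeta>j\}$ we have $\Gamma_j\ge cy^{-2}\ind{Y_j\le y}$. Treating $i\le j/2$ and $i>j/2$ separately, we see that
\[
N_i:=i^2s_i\ge c\min\big(i,\ j-i+d_j^{2\eps}\big)\ge cd_i^{2\eps}.
\]
Thus Lemma \ref{lem:taylor} applies with $w=0$ and $\rho=C\sqrt{s_i}$. We have $\sum_iN_i^{-3/2}\le Ck^{-\eps}$ and $\sum_i\iota_iN_i^{-1/2}\le Ck^{-\eps}$. For the remaining terms, use
\[
\frac{\sqrt{s_i}}{N_i}\le\frac{d_i^{\eps-1}}{N_i^{1/2}}\le d_i^{-3(1-\eps)/2}+N_i^{-3/2}.
\]
So the errors in Lemma \ref{lem:taylor} add up to at most $Ck^{-\eps}A^*$.

It remains to account for stopping at $\zeta$. We have
\[
\Q[\Gamma_{i+1};\zeta>i+1]\le\Q[\Gamma_{i+1};\zeta>i]+\Q[\Gamma_{i+1}^-;\zeta>i].
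\]
If $\Gamma_{i+1}<0$, then $Y_{i+1}<-3\beta_i/2$. On $\{\zeta>i\}$, \eqref{expmom} bounds the conditional probability of this event by $Ce^{-d_i^\eps/2}e^{-Y_i^+/\beta_i}$. Hence
\[
\Q[\Gamma_{i+1}^-;\zeta>i]\le CA^*e^{-d_i^\eps/2}\beta_i^2/s_i\le CA^*e^{-d_i^\eps/2}.
\]
Summing over $i$ and taking the supremum over $(j,y)$, we obtain $A^*\le CA(x)+Ck^{-\eps}A^*$. For large $k$ the last term can be absorbed.
\end{proof}

\subsection{The barrier holds at all sites}

\begin{proposition}\label{prop:barrier}
The event $\Omega:=\Omega_0\cap\{\zeta=\infty\}$ satisfies $\P^\circ(\Omega^c)\le C/k$.
\end{proposition}

\begin{proof}
Let $k<j\le J$. On $\{\zeta\ge j\}$, \eqref{U} gives $\E_{j-1}\exp(\delta\av{K_{t_j}}_j(x))\le e^{Cj^2}$. The field $\av{K_{t_j}}_j$ changes by a bounded factor over a distance $\bar t_j^{\,1/2}$. Let
\[
O_j:=\big\{\max_{x\in\Lambda}\av{K_{t_j}}_j(x)\le C'j^2\big\}.
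\]
For a large constant $C'$, a union bound over $Ck^2e^j$ sites gives $\P^\circ(\zeta\ge j,\,O_j^c)\le e^{-j^2}$.

Let $\chi$ be a smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\Xi:=j(Y_j+\beta_j)$. The function $\chi(\Xi)$ has finite support, and on $\{\zeta=j\}$ it takes the value $1$. Summing its mixed difference over a quadrant, we get on this event
\[
1\le\sum_x|\nabla_1\nabla_2\,\chi(\Xi)(x)|.
\]
The summand is at most $C(|\nabla_1\Xi|^2+|\nabla_2\Xi|^2+|\nabla_1\nabla_2\Xi|)(x)$. It vanishes unless $\Xi<1$ at one of the four sites of $x+\{0,1\}^2$. At such a site $Y_j\le-\beta_j/2$, and on $\Omega_0$ the site lies in $\Lambda$. By Lemma \ref{lem:rw}, the fields $\bar t_j^{\,1/2}\nabla_1\Xi$, $\bar t_j^{\,1/2}\nabla_2\Xi$, $\bar t_j\nabla_1\nabla_2\Xi$ and their bounded translates are fluctuations of order $j$. Hence, on $\Omega_0\cap\{\zeta=j\}$,
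\[
1\le\frac C{\bar t_j}\sum_X\sum_{x\in\Lambda}\big(1+X(x)^2\big)\ind{Y_j(x)\le-\beta_j/2},
\]
where $X$ runs over twelve fluctuations.

On $O_j$, \eqref{HW} and \eqref{line} show that every site counted here has $H_j(x)\ge j-2\log j+d_j^\eps/3$. We pass to $\Q_x$ and use Lemma \ref{lem:fluct} with $\rho=\beta_j$, Proposition \ref{prop:ballot} and \eqref{mass}:
\[
\P^\circ(\Omega_0,\,O_j,\,\zeta=j)\le\frac C{\bar t_j}\,j^2e^{-j-d_j^\eps/3}\sum_{x\in\Lambda}e^{H_k(x)}k^4\beta_j^2\le Ck^6d_j^{2\eps}e^{-d_j^\eps/3}.
\]
Since $d_j\ge k$ takes each value at most twice, the sum over $j$ is at most $C/k$.
\end{proof}

Together with Lemma \ref{lem:adm}, this shows that
\begin{equation}\label{deltak}
\delta_k:=\limsup_{n\to\infty}\P^*(\text{generation $n-t_k$ is not admissible, or $\Omega$ fails})\xrightarrow[k\to\infty]{}0.
\end{equation}
On $\Omega$ we have $\max\eta\le2k^\eps$ and $H_J=L-2\log L+\eta+O(1)$. By Proposition \ref{prop:ballot}, for $y\ge0$,
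\[
\E^\circ\big[\#\{x:\eta(x)\ge-y\};\,\Omega\big]\le Ce^y\frac{L^2}n\sum_{x\in\Lambda}e^{H_k(x)}k^2\Big(\beta_J+\frac yJ\Big)^2\le C(k,y).
\]
Consequently, under $\P^*$ and for every $y$,
\begin{equation}\label{tight}
\max_x\eta(x)^+,\quad\#\{x:\eta(x)\ge-y\}\quad\text{and}\quad\max_{x:Z_n(x)\ge1}\frac{\|x\|}{\sqrt n}\quad\text{are tight.}
\end{equation}

\section{Critical chaos: proof of the convergence in Theorem \ref{thm:chaos}}\label{sec:chaos}

\subsection{A law of large numbers across scales}

Let $k\le j_1\le j_2\le J$, and let $G_s=g_s*\varpi$ be as in \eqref{Gbd}. Consider numbers $s_i$, $j_1\le i\le j_2$, such that
\begin{equation}\label{cond}
s_i-\tau_i\ \text{ is constant},\qquad i^2s_i\ge cd_i^{1-14\eps},\qquad i(\sqrt{s_i}+w)\le Cd_i^{1/2+\eps}.
\end{equation}
Given weights $f_x\in[0,1]$, which may depend on the initial configuration, set
\begin{equation}\label{defDi}
D_i:=\frac1n\sum_{x\in\Lambda}f_x\,e^{H_i(x)}G_{s_i}(Y_i(x)),\qquad
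\cA:=\frac1n\sum_{x\in\Lambda}f_x\,e^{H_k(x)}A(x)\le Ck^4.
\end{equation}

\begin{proposition}\label{prop:lln}
With $d:=\min(d_{j_1},d_{j_2})$, we have
\[
\E^\circ\big[|D_{j_2}-D_{j_1}|;\,\zeta=\infty\big]\le C\big(\cA+\sqrt\cA\big)d^{-1/4}.
\]
\end{proposition}

\begin{proof}
Write $D_{i+1}=D'_{i+1}+D''_{i+1}$, where $D'_{i+1}$ collects the sites with $Y_i(x)\le\beta_i$. On $\{\zeta=\infty\}$,
\[
D_{j_2}-D_{j_1}=\sum_{i=j_1}^{j_2-1}\ind{\zeta>i}\Big\{(\E_iD_{i+1}-D_i)+(D'_{i+1}-\E_iD'_{i+1})+(D''_{i+1}-\E_iD''_{i+1})\Big\}.
\]
We bound the three sums in $L^1(\P^\circ)$. Note that $d_i\ge d$ throughout.

\textbf{Step 1.} For the first sum, pass to $\Q_x$ and apply Lemma \ref{lem:taylor} with $\lambda=\lambda'=0$ and $\rho=Cd_i^{1/2+\eps}/i$. Here $\rho^2/s_i\le Cd_i^{16\eps}$. By Proposition \ref{prop:ballot},
\[
\E^\circ\big[|\E_iD_{i+1}-D_i|;\,\zeta>i\big]\le C\cA\big(d_i^{-3/2+37\eps}+\iota_id_i^{-1/2+23\eps}\big).
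\]
As $37\eps<1/4$, these terms add up to at most $C\cA d^{-1/4}$.

\textbf{Step 2.} Since $G_s$ is odd, $|G_s(y)|\le Cs^{-3/2}|y|$. If $\zeta>i$ and $Y_i\le\beta_i$, then $\Q_i|Y_{i+1}|\le C\beta_i$. Hence
\[
\E^\circ\big[|D'_{i+1}|;\,\zeta>i\big]\le C\cA\,\beta_i^3s_i^{-3/2}\le C\cA\,d_i^{-3/2+24\eps}.
\]
The second sum therefore obeys the same bound as the first.

\textbf{Step 3.} The third sum has orthogonal terms. Work on $\{\zeta>i\}$, given $\cG_i$. Then $D''_{i+1}$ is a function of the independent families of the particles $u$ of generation $n-t_i$. By the Efron--Stein inequality \cite[Theorem 3.1]{BLM13}, its variance is at most $\sum_u\E_i\Delta_u^2$, where $\Delta_u$ is the change caused by deleting the descendants of $u$.

This deletion lowers $H_{i+1}(x)$ by at most $CU_u(x)/i$ and raises $Y_{i+1}(x)$ by at most $CU_u(x)/i^2$. Let $\sum''$ denote summation over the $x\in\Lambda$ with $Y_i(x)>\beta_i$. By \eqref{Gbd},
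\[
|\Delta_u|\le\frac C{n\,i\,s_i}\sum\nolimits''f_x\,e^{H_{i+1}(x)}U_u(x).
\]
Let $N_u$ be the number of descendants of $u$ in generation $n-t_{i+1}$. Then $\sum_xU_u(x)\le CN_u$, so
\[
\Delta_u^2\le\frac C{(n\,i\,s_i)^2}\sum\nolimits''f_x\,e^{2H_{i+1}(x)}U_u(x)N_u.
\]
We have $\E_iN_u^2\le C\bar t_i$. Using independence of the families, \eqref{expmom}, \eqref{U} and the Cauchy--Schwarz inequality, we get
\[
\E_i\big[e^{2H_{i+1}(x)}U_u(x)N_u\big]\le Ce^{2H_i(x)}\,\E_i\big[e^{CU_u(x)/i}U_u(x)N_u\big]\le Ce^{2H_i(x)}\big(\bar t_iK_{t_i}(x-S_u)\big)^{1/2}.
\]
Summing over $u$ with \eqref{dens} gives
\[
\Var(D''_{i+1}\mid\cG_i)\le\frac{C\bar t_i}{n^2s_i^2}\sum\nolimits''f_x\,e^{2H_i(x)}.
\]
For the sites in this sum, \eqref{line} implies $\frac{\bar t_i}ne^{H_i}\le Ci^{-2}d_i^Ce^{-d_i^\eps/2}e^{-Y_i/\beta_i}$. We use the other factor $e^{H_i}$ to pass to $\Q_x$. By \eqref{layer} and Proposition \ref{prop:ballot},
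\[
\E^\circ\big[\Var(D''_{i+1}\mid\cG_i);\,\zeta>i\big]\le C\cA\,\frac{\beta_i^2}{i^2s_i^2}\,d_i^Ce^{-d_i^\eps/2}\le C\cA\,d_i^{-2}.
\]
So the third sum has $L^2$ norm at most $C\sqrt{\cA/d}$.
\end{proof}

\subsection{Construction of the limit measure}

Let $f\colon\R^2\to[0,1]$ be continuous, or the indicator of a rectangle. Define
\[
\cD^n_j(f):=\frac1n\sum_{x\in\Z^2}f(x/\sqrt n)\,\Psi_j\Big(\frac{M_j(x)}{\alpha\kappa_j^2}\Big).
\]
By \eqref{inv} and the local limit theorem, $M_j(\lfloor\sqrt n\,\cdot\rfloor)$ converges in law, in $L^1(\R^2)$, to $\X_{1-e^{-j}}*p_{e^{-j}}$. The function $\Psi_j$ is Lipschitz and vanishes at $0$. Hence
\begin{equation}\label{Dlim}
\cD_j^n(f)\ \text{ under }\P^*\ \xrightarrow[n\to\infty]{\mathrm{(d)}}\ \cD_j(f)\ \text{ under }\N_{1/2},
\end{equation}
jointly for finitely many pairs $(j,f)$, and jointly with \eqref{inv}.

\begin{lemma}\label{lem:coarse}
Fix $j\ge k$ and take $f_x=f(x/\sqrt n)$ in \eqref{defDi}. If $w\to0$ and $s_j-\tau_j\to0$ as $n\to\infty$, then
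\[
\limsup_{n\to\infty}\E^\circ\big[|D_j-\cD_j^n(f)|;\,\Omega\big]\le C(k)\,j^{-1/4}.
\]
\end{lemma}

\begin{proof}
Since $\Psi_j(z)\le e^{2j}z$, the sites outside $\Lambda$ are handled by \eqref{out}. Let $x\in\Lambda$, $\widehat W:=M_j/(\alpha\kappa_j^2)$ and $\rho:=2/\sqrt j$. On $\Omega$ and for large $n$, \eqref{ends} and \eqref{HW} give
\[
|\kappa_j\widehat W-H_j|\le C\min\Big(1,\frac{\log j+|X|}j\Big),\qquad
|1-\widehat W-Y_j|\le\frac{C\log j}{j^2},\qquad\Big|\frac2{\kappa_j}-s_j\Big|\le\frac{C\log j}{j^3}.
\]
Removing the positive part in \eqref{defD} changes the factor $g$ by at most $Cj^{3/2}\beta_j\ind{Y_j\le\beta_j}$. The term $-1$ in \eqref{defD} is also harmless, because either $e^{H_j}\ge j$ or $|g_{2/\kappa_j}(1-\widehat W)|\le e^{-cj}$. With \eqref{Gbd}, we obtain
\[
\big|\Psi_j(\widehat W)-e^{H_j}G_{s_j}(Y_j)\big|\le Ce^{H_j}\,j\,e^{-|Y_j|/\rho}\big(j^{-1/4}+|X|/j\big).
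\]
Pass to $\Q_x$, and apply Lemma \ref{lem:fluct}, Proposition \ref{prop:ballot} and \eqref{mass}.
\end{proof}

Apply Proposition \ref{prop:lln} and Lemma \ref{lem:coarse} with $w=0$, $s_i=\tau_i$ and fixed $j_1\le j_2$. By \eqref{deltak} and \eqref{Dlim}, for every $a>0$,
\[
\N_{1/2}\big(|\cD_{j_2}(f)-\cD_{j_1}(f)|>a\big)\le\delta_k+C(k)j_1^{-1/4}/a.
\]
So $(\cD_j(f))_j$ is Cauchy in probability. Using a countable dense family of functions $f$, we see that $\cD_j$ converges in probability to a finite measure $\cD$ on the one-point compactification of $\R^2$. By \eqref{out}, $\cD$ is carried by the closed disc of radius $3k$ with probability at least $1-\delta_k$. Thus it has no mass at infinity. This proves the convergence in Theorem \ref{thm:chaos} under $\N_{1/2}$, and hence under $\N_1$. Positivity will be deduced in Section \ref{sec:end} from the following bound.

\subsection{A lower bound for the maximum}

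\begin{proposition}\label{prop:lower}
We have $\lim_{y\to\infty}\limsup_{n\to\infty}\P(\max_xh_n(x)<-y\mid Z_n\ge1)=0$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first start from a favourable configuration. Fix a large $k$. Choose $\lceil e^{\sqrt k}\rceil$ points $x_l$ in the unit disc, at mutual distances at least $ke^{-k/2}$, and let $B_l$ be the open disc of radius $e^{-k}$ around $x_l$. Define $a$ by $a\,p_{e^{-k}}(0)=\alpha\kappa_k^2(1-k^{-1/2})$. Consider a configuration of generation $n-t_k$ with exactly $\lfloor an\rfloor$ particles in each $\sqrt nB_l$ and none elsewhere. For large $n$,
\[
W_k(x)=(1-k^{-1/2})\sum_l\exp\Big(-\frac54e^k\Big\|\frac x{\sqrt n}-x_l\Big\|^2\Big)+O(1/k).
\]
Hence $\min Y_k=k^{-1/2}+O(1/k)$ and $\max H_k=\kappa_k-\sqrt k+O(1)$. Also $\sum_xH_k(x)\le Cke^{\sqrt k-k}n$. It follows that $\sum_x(e^{H_k(x)}-1)\le Ck^{1+b}n$. Since $b<1$, the configuration is admissible.

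In \eqref{defDi}, take $f_x=\ind{Y_k(x)\le2k^{-1/2}}$, $w=0$, $j_1=k$, $j_2=J$ and $s_i=\tau_i-\tau_J+k/J^2$. Then $i^2s_i\asymp d_i$, so \eqref{cond} holds. Where $f_x=1$ we have $g_{s_k}(Y_k(x))\asymp k\asymp A(x)$, and therefore $D_k\ge c\cA$. The discs of radius $e^{-k/2}\sqrt{n/k}$ around the points $\sqrt nx_l$ show that $\cA\ge ck^b\ge1$. By Propositions \ref{prop:barrier} and \ref{prop:lln}, with probability $1-O(k^{-1/4})$ we have $\zeta=\infty$ and $D_J\ge c\cA/2$.

On the other hand, by \eqref{Gbd} and \eqref{layer}, the sites with $Y_J\ge k/J$ contribute at most $C\cA e^{-\sqrt k/2}$ to $\E^\circ[D_J;\zeta=\infty]$. So with probability at least $1/2$ some site has $Y_J<k/J$, and then $\max\eta\ge-2k$.

\textbf{Step 2.} Given $\X_{1/2}\neq0$, the measure $\X_{1-e^{-k}}$ is a Poisson sum of clusters, and a cluster charges any given $B_l$ with positive intensity. Hence $\X_{1-e^{-k}}(B_l)>a$ for all $l$ with positive $\N_{1/2}$-probability. By \eqref{inv}, generation $n-t_k$ contains a configuration as in Step 1 with $\P^*$-probability bounded away from $0$. Additional particles can only increase $V_n$. So there are $p>0$ and $y_1$ such that
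\[
\P\big(\max_xh_n(x)\ge-y_1\big)\ge p/n\qquad\text{for all large }n.
\]

\textbf{Step 3.} Let $\delta\in(0,1/2)$ and $n'=\lfloor\delta n\rfloor$. Apply the last bound to the descendants of each particle of generation $n-n'$. The level $-y_1$ for $h_{n'}$ corresponds to the level $-y_1+2\log\delta+o(1)$ for $h_n$. Therefore, for large $n$,
\[
\P\big(\max_xh_n(x)<-y_1+2\log\delta-1\mid Z_n\ge1\big)\le\frac{\E\big[e^{-pZ_{n-n'}/n'};\,Z_{n-n'}\ge1\big]}{\P(Z_n\ge1)}.
\]
By the theorems of Kolmogorov and Yaglom, the right-hand side has a limit that is at most $C\delta/p$.
\end{proof}

\section{The last generations: Gaussian and Poisson approximation}\label{sec:last}

Let $\Theta$ be the set of Lipschitz functions $\theta\colon\R\to[0,1]$ that vanish on some half-line $(-\infty,-y_0]$. Let $B$ be a compact rectangle or the whole plane. For $\theta\in\Theta$ and $y\in\R$, put
\[
\Pi_n(B,\theta,y):=\prod_{x\in\Z^2\cap\sqrt nB}\big(1-\theta(\eta(x)+y)\big).
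\]

\begin{proposition}\label{prop:last}
For each $\theta\in\Theta$ there are numbers $c_\ell(\theta)\in[0,\infty)$, which do not depend on $B$ or $y$, such that
\[
\lim_{\ell\to\infty}\limsup_{j\to\infty}\limsup_{n\to\infty}
\E^*\Big|\E\big[\Pi_n(B,\theta,y)\mid\cG_{J-\ell}\big]-\exp\big(-e^yc_\ell(\theta)\,\cD_j^n(\mathbf 1_B)\big)\Big|=0.
\]
\end{proposition}

\begin{proof}
By \eqref{deltak}, we may fix $k$, work under $\P^\circ$, and disregard the event $\Omega^c$. In this proof, constants may depend on $k$, $\theta$ and $y$. A quantity is \emph{negligible} if it tends to $0$ when $n\to\infty$ and then $\ell\to\infty$. Set
\[
j_2:=J-\ell,\qquad R:=e^{\ell/100},\qquad r:=\lfloor\ell^{1-14\eps}\rfloor,\qquad u_0:=\ell^{1/2-6\eps},\qquad u_1:=\ell^{1/2+\eps},
\]
\[
z(x):=q_{j_2}Y_{j_2}(x),\qquad\sm(x):=e^{-\omega_\ell-z(x)},\qquad\cS:=\{x\in\Lambda\cap\sqrt nB:z(x)\le\ell^{3/2}\}.
\]
Let $\cS^+$ be the set of sites within distance $R$ of $\cS$.

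\textbf{Step 1. The configuration at scale $j_2$.} On $\{\zeta>j_2\}$, \eqref{ends} and \eqref{HW} give, for large $n$,
\begin{equation}\label{mH}
\frac{q_{j_2}^2}n\,e^{H_{j_2}(x)}=\sm(x)\exp\big(O(|X(x)|/L+e^{-\ell})\big),
\end{equation}
and the exponent is bounded. By Lemma \ref{lem:fluct}, Proposition \ref{prop:ballot} and \eqref{mass}, every fluctuation $X$ of order $j_2$ satisfies
\begin{equation}\label{mbd}
\E^\circ\Big[\sum_{x\in\Lambda}\sm(x)\big(1+X(x)^2\big)e^{-z(x)^+/u};\,\zeta>j_2\Big]\le Cu^2,\qquad u\ge2\ell^\eps.
\end{equation}
Since $H_k$ is bounded, the same sum over a deterministic set of $o(n)$ sites has expectation $o(1)$. We claim that on $\{\zeta>j_2\}$, outside a $\cG_{j_2}$-measurable event of negligible probability:
\begin{enumerate}
\item[(a)] $\sum_{x\in\Lambda}\sm(x)e^{-z(x)^+/(2u_1)}\le\ell^{1+3\eps}$ and $\sum_{x\in\cS}\sm(x)\le\ell^4$. In particular $|\cS^+|\le e^{2\ell^{3/2}}$.
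\item[(b)] $\sum_{x\in\cS}\sm(x)\sum_{\|x'-x\|\le R}|z(x')-z(x)|\le e^{-\ell/4}$.
\item[(c)] $\cS^+\subset\sqrt nB$, and $|Z_{n-T_\ell}(x')-\alpha L^2|\le L^{3/2}$ for all $x'$ within distance $2T_\ell$ of $\cS$.
\end{enumerate}
Each item follows from \eqref{mbd} and Markov's inequality. For (b), note that when $\|v\|\le R$, the field $z(\cdot+v)-z(\cdot)$ is $Re^{-\ell/2}$ times a fluctuation. For (c), only $o(n)$ sites lie within distance $R$ of the boundary of $\sqrt nB$. Moreover, $M_{j_2}=\alpha L^2+O(L\log L)$ on $\cS$, and for fixed $v$ and $\ell$ the field $(Z_{n-T_\ell}(\cdot+v)-M_{j_2})/L$ is a bounded multiple of a fluctuation.

Next we discard the sites with $z(x)>\ell^{3/2}$. Fix $y'$. Iterating \eqref{expmom} gives
\[
\Q_x\big(\eta(x)\ge-y',\ \zeta=\infty\mid\cG_{j_2}\big)\le C^\ell e^{-z(x)^+/2}\ind{\zeta>j_2}.
\]
On this event $e^{-H_J(x)}\le CL^2/n$. By \eqref{layer}, the expected number on $\Omega$ of sites with $\eta(x)\ge-y'$ and $z(x)>\ell^{3/2}$ is at most $C^\ell e^{-\ell^{3/2}/4}$. So, on $\Omega$ and up to a negligible probability,
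\begin{equation}\label{onlyS}
\eta(x)+y<-y_0-1\qquad\text{for all }x\in\sqrt nB\setminus\cS.
\end{equation}

\textbf{Step 2. A Gaussian model.} Condition on $\cG_{j_2}$, and assume $\zeta>j_2$ and (a)--(c). The vector
\[
\Big(\frac{M_{J-i}(x)-M_{j_2}(x)}{\alpha L}:\ 0\le i\le\ell,\ x\in\cS^+\Big)
\]
has dimension bounded in $n$. For fixed $\ell$, it is a sum of $O(L^2)$ independent centred vectors with third moments $O(L^{-3})$. Hence the central limit theorem applies, uniformly over the configurations considered.

To find the covariance, consider the martingales $\E[Z_n(x)\mid\cF_\cdot]$ and $\E[Z_n(x')\mid\cF_\cdot]$. When $s$ generations remain, a particle at $v$ contributes
\[
\sum_{v'}\nu(v'-v)P_{s-1}(x-v')P_{s-1}(x'-v')+(\sigma^2-1)P_s(x-v)P_s(x'-v)
\]
to the covariance of their next increments. The sum of this over $v$ is $(P_{2s-2}+(\sigma^2-1)P_{2s})(x-x')$. By (c), the mean number of particles at each relevant site $v$ is $(1+o(1))\alpha L^2$. The limit is therefore $\sum_{i<i'\le\ell}\gamma_{i'}(x)$, where
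\[
\gamma_i:=\sum_{T_{i-1}<s\le T_i}P_{s-1}*\xi_s
\]
and the $\xi_s$ are independent stationary centred Gaussian fields with covariance $\alpha^{-1}(P_0+(\sigma^2-1)P_2)$.

In the definition of $\gamma_i$, we now restrict each $P_{s-1}$ to the disc of radius $\ell^2e^{i/2}$. This changes $\gamma_i(x)$ by a Gaussian variable of variance $O(e^{-\ell^2})$, and we keep the same notation. The fields $\gamma_i$ are then independent and stationary, $\gamma_i$ has range at most $3\ell^2e^{i/2}$, and
\begin{equation}\label{gam}
\Var\gamma_i(x)=2(\omega_i-\omega_{i-1})+O(e^{-i}),\qquad\Var\big(\gamma_i(x)-\gamma_i(x')\big)\le C\|x-x'\|e^{-i/2}.
\end{equation}
Let $\mathbb P$ be their law, and define
\[
z_i(x):=z(x)-y+2(\omega_\ell-\omega_i)-\sum_{i<i'\le\ell}\gamma_{i'}(x),\qquad0\le i\le\ell.
\]
For $j'=J-i$ we have the identity
\[
q_{j'}Y_{j'}-z=(q_{j'}-q_{j_2})\Big(a_n+\frac{M_{j_2}}{\alpha q_{j_2}q_{j'}}\Big)-\frac{M_{j'}-M_{j_2}}{\alpha q_{j'}}.
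\]
On $\cS^+$, the first term on the right tends to $2(\omega_\ell-\omega_i)$. So we can couple the CBRW and the Gaussian model in such a way that, up to a negligible probability,
\[
|q_{J-i}Y_{J-i}(x)-y-z_i(x)|\le e^{-\ell^2/4}\qquad\text{for all }i\le\ell,\ x\in\cS^+.
\]

Given the Gaussian fields, \emph{mark} each $x\in\cS^+$ independently with probability $\theta(-z_0(x))$. By (a) and \eqref{onlyS}, we may replace $\E[\Pi_n(B,\theta,y)\mid\cG_{j_2}]$ by $\mathbb P(\text{no site is marked})$. Through the coupling, we may also disregard two events: that a site outside $\cS$ is marked, and that $z_i(x)<-3\ell^\eps$ for some $i$ and some $x\in\cS$. The first is excluded by \eqref{onlyS}, and the second by $\zeta=\infty$.

\textbf{Step 3. Marked sites keep away from the barrier.} Let $\widetilde{\mathbb P}_x$ be the law $\mathbb P$ tilted by $\exp(\sum_{i\le\ell}\gamma_i(x))$. For any variable $\Xi\ge0$,
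\begin{equation}\label{tilt}
\mathbb E[\Xi]=\mathsf c_\ell\,e^y\,\sm(x)\,\widetilde{\mathbb E}_x\big[e^{z_0(x)}\Xi\big],\qquad
\mathsf c_\ell:=\exp\Big(\frac12\sum_{i\le\ell}\Var\gamma_i(0)-\omega_\ell\Big)\asymp1.
\end{equation}
A marked site has $z_0(x)\le y_0$, so the factor $e^{z_0(x)}$ will be bounded. By \eqref{gam}, under $\widetilde{\mathbb P}_x$ the sequence $z_\ell(x),z_{\ell-1}(x),\dots$ is a Brownian motion observed at intervals of length $2+O(e^{-i})$, plus a deterministic term $O(e^{-i})$. Except with probability $\ell e^{-c\ell^{2\eps}}$, this Brownian motion moves by less than $\ell^\eps/2$ within each interval. The reflection principle therefore gives, for $\ell/100\le i\le\ell$ and $u\ge-3\ell^\eps$,
\begin{equation}\label{gballot}
\widetilde{\mathbb P}_x\Big(z_0(x)\le y_0,\ \min_{i'\le i}z_{i'}(x)\ge-3\ell^\eps\ \Big|\ z_i(x)=u\Big)\le C(u+4\ell^\eps)\,\ell^{2\eps-3/2}.
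\end{equation}
Call $x$ \emph{good} if
\[
\min_{0\le i\le\ell}z_i(x)\ge-3\ell^\eps,\qquad\min_{\ell/100\le i\le\ell}z_i(x)\ge u_0,\qquad2u_0\le z_{\ell-r}(x)\le u_1.
\]
Consider the marked sites of $\cS$ that satisfy the first condition but are not good. For those with $z(x)>u_1$ or $z_{\ell-r}(x)>u_1$, use a Gaussian tail bound. For the others, apply \eqref{gballot} at the largest $i\ge\ell/100$ with $z_i(x)<2u_0$. By \eqref{tilt} and (a), the expected number of these sites is at most
\[
C\ell^4e^{-c\ell^{2\eps}}+C\ell^{1+3\eps}u_0\,\ell^{2\eps-3/2}\le C\ell^{-\eps}.
\]
So we may assume that all marked sites are good.

\textbf{Step 4. Poisson approximation.} For $x\in\cS$, let $I_x$ be the indicator that $x$ is marked and good, and that no lexicographically smaller site within distance $R$ of $x$ is marked. By Steps 2 and 3, we may replace $\mathbb P(\text{no site is marked})$ by $\mathbb P(\sum_xI_x=0)$.

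Write $x\sim x'$ if $\|x-x'\|\le4\ell^2e^{\ell/2}$. Then $I_x$ is independent of $(I_{x'})_{x'\not\sim x}$. The Chen--Stein bound \cite[Theorem 1]{AGG89} states that
\begin{equation}\label{CS}
\Big|\mathbb P\Big(\sum_xI_x=0\Big)-\exp\Big(-\sum_x\mathbb EI_x\Big)\Big|\le\sum_{x\sim x'}\mathbb EI_x\,\mathbb EI_{x'}+\sum_{x\sim x',\,x\ne x'}\mathbb E[I_xI_{x'}].
\end{equation}
If $0<\|x-x'\|\le R$, then $I_xI_{x'}=0$. If $\|x-x'\|>R$, let $i\le\ell$ be the largest integer with $3\ell^2e^{i/2}<\|x-x'\|$. Then $i\ge\ell/100$. Given $(\gamma_{i'})_{i'>i}$, the variables $z_0(x)$ and $z_0(x')$ are independent. On $\{z_i(x')\ge u_0\}$, the exponential Markov inequality bounds the conditional probability of $\{z_0(x')\le y_0\}$ by $Ce^{-i-u_0}$. Hence
\[
\mathbb E[I_xI_{x'}]\le C\sm(x)e^{-i-u_0}.
\]
For given $x$ and $i$ there are at most $C\ell^4e^i$ such sites $x'\sim x$. In the same way, $\mathbb EI_x\le C\sm(x)$ and $\mathbb EI_{x'}\le Ce^{-\ell-u_0}$. By (a), the right-hand side of \eqref{CS} is at most $C\ell^9e^{-u_0}$.

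\textbf{Step 5. The Poisson parameter.} In the definition of $I_x$, replace $z_0(x')$ by $z_0(x')-z_{\ell-r}(x')+z_{\ell-r}(x)$ at the neighbouring sites $x'$. Since $\theta$ is Lipschitz, this changes $\mathbb EI_x$ by at most
\[
C\sm(x)\sum_{\|x'-x\|\le R}\widetilde{\mathbb E}_x\big|z_{\ell-r}(x')-z_{\ell-r}(x)\big|.
\]
The difference here is $z(x')-z(x)$ plus a Gaussian variable whose variance and tilted mean are $O(Re^{-(\ell-r)/2})$, by \eqref{gam}. By (a) and (b), the sum of these errors over $\cS$ is negligible.

After this replacement, the field $z_{\ell-r}$ enters only through its value at $x$. Consider the model that uses only $\gamma_1,\dots,\gamma_{\ell-r}$ and starts from the constant field $z_{\ell-r}\equiv u$, with goodness required only for $i\le\ell-r$. In this model, let $\varphi(u):=\widetilde{\mathbb E}_0[e^{z_0(0)}I_0]$. This function depends only on $\ell$ and $\theta$. By \eqref{gballot},
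\[
0\le\varphi(u)\le Cu\,\ell^{2\eps-3/2}\ind{2u_0\le u\le u_1}.
\]
The constraints $z_i(x)\ge u_0$ for $i>\ell-r$ can be dropped at a cost $Cre^{-cu_0^2/r}$, because the walk would have to climb from $u_0$ to $2u_0$ within $r$ steps. Note that $u_0^2/r\ge\ell^{2\eps}$. Let $\mathsf n$ be the centred normal density with variance $\mathsf s:=\sum_{\ell-r<i\le\ell}\Var\gamma_i(0)\asymp r$. By \eqref{tilt} and (a), up to a negligible error,
\begin{equation}\label{param}
\sum_{x\in\cS}\mathbb EI_x=e^y\sum_{x\in\cS}\sm(x)\,\Phi(z(x)-y),\qquad
\Phi(z):=\mathsf c_\ell\int\varphi(u)\big(\mathsf n(z-u)-\mathsf n(z+u)\big)\d u.
\end{equation}
We could insert the term $\mathsf n(z+u)$ because $z(x)-y+u\ge u_0$ on the support of $\varphi$.

Since $\mathsf n(z-u)-\mathsf n(z+u)=(2\pi)^{-1/2}\int_{-u}^ug_{\mathsf s}(z+v)\d v$, we have $\Phi=c_\ell(\theta)\,g_{\mathsf s}*\varpi_\ell$, where $\varpi_\ell$ is a symmetric probability measure on $[-u_1,u_1]$ and
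\[
c_\ell(\theta):=\mathsf c_\ell\sqrt{2/\pi}\int u\,\varphi(u)\d u\le C\ell^{5\eps}.
\]
By \eqref{Gbd}, $|\Phi'(z)|\le C\ell^{5\eps}r^{-3/2}e^{-|z|/(2u_1)}$. By (a), replacing $\Phi(z(x)-y)$ by $\Phi(z(x))$ in \eqref{param} costs $O(\ell^{29\eps-1/2})$. By \eqref{mH} and \eqref{mbd}, we may then extend the sum to $\Lambda\cap\sqrt nB$ and replace $\sm(x)$ by $q_{j_2}^2e^{H_{j_2}(x)}/n$, with an error of negligible expectation.

Finally, $q^2g_{\mathsf s}(z)=g_{\mathsf s/q^2}(z/q)$. So the resulting sum equals $e^yc_\ell(\theta)D_{j_2}$, where $D_{j_2}$ is given by \eqref{defDi} with $f_x=\mathbf 1_B(x/\sqrt n)$, $s_{j_2}=\mathsf s/q_{j_2}^2$, and $\varpi$ the image of $\varpi_\ell$ under division by $q_{j_2}$. Thus $w=u_1/q_{j_2}$. Condition \eqref{cond} holds with $j_1=j$: for $i\le j_2/2$ we have $i^2s_i\asymp i\asymp d_i$, and for $i>j_2/2$ we have $i^2s_i\asymp j_2-i+r$ and $d_i\asymp j_2-i+\ell$. Proposition \ref{prop:lln} and Lemma \ref{lem:coarse} now give
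\[
\limsup_{n\to\infty}\,c_\ell(\theta)\,\E^\circ\big[|D_{j_2}-\cD_j^n(\mathbf 1_B)|;\,\Omega\big]\le C\ell^{5\eps}\big(\ell^{-1/4}+j^{-1/4}\big).
\]
Let $j\to\infty$, then $\ell\to\infty$, and lastly $k\to\infty$.
\end{proof}

\section{Limit laws: proofs of Theorems \ref{thm:chaos}, \ref{thm:max} and \ref{thm:ext}}\label{sec:end}

Let $B_1,\dots,B_p$ be disjoint compact rectangles whose boundaries are almost surely $\cD$-null, or let $p=1$ and $B_1=\R^2$. For fixed $\ell$ and large $n$, the variables $\Pi_n(B_l,\theta_l,y)$ are independent given $\cG_{J-\ell}$, because jumps are bounded. Let $\Upsilon$ be a bounded Lipschitz function of the values of a measure-valued process at finitely many times in $\mathbb T:=\{1-e^{-j}:j\ge1\}\cup\{1\}$. In $\Upsilon(\X^n)$ we may replace generation $n$ by generation $n-T_\ell$, with an error that tends to $0$ in probability. Proposition \ref{prop:last}, \eqref{Dlim} and the convergence of $\cD_j$ then give
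\begin{equation}\label{key}
\lim_{\ell\to\infty}\limsup_{n\to\infty}\bigg|\E^*\Big[\Upsilon(\X^n)\prod_l\Pi_n(B_l,\theta_l,y)\Big]
-\N_{1/2}\Big[\Upsilon(\X)\exp\Big(-e^y\sum_lc_\ell(\theta_l)\cD(B_l)\Big)\Big]\bigg|=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:max} and end of the proof of Theorem \ref{thm:chaos}]
Take $\Upsilon=1$ and $B_1=\R^2$. In \eqref{key}, the first term does not depend on $\ell$ and the second does not depend on $n$. So both converge, to the same limit.

If $\cD=0$ almost surely, this limit would be $1$ for all $\theta$ and $y$, contrary to Proposition \ref{prop:lower}. Hence $c\mapsto\N_{1/2}[e^{-c\cD(\R^2)}]$ is strictly decreasing, and $c_\ell(\theta)$ converges to some $c(\theta)\in[0,\infty]$. By \eqref{tight}, the common limit tends to $1$ as $y\to-\infty$. Therefore $c(\theta)<\infty$.

For $\delta>0$ let $\theta_\delta(h):=\min(1,h^+/\delta)$. Then
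\[
\Pi_n(\R^2,\theta_\delta,\delta-y)\le\ind{\max\eta\le y}\le\Pi_n(\R^2,\theta_\delta,-y).
\]
These inequalities give $c(\theta_\delta)\le e^{\delta'}c(\theta_{\delta'})$ for all $\delta,\delta'>0$. So $c(\theta_\delta)$ has a finite limit $c'$ as $\delta\to0$, and
\begin{equation}\label{maxstar}
\lim_{n\to\infty}\P^*(\max\eta>y)=\N_{1/2}\big[1-\exp\big(-c'e^{-y}\cD(\R^2)\big)\big].
\end{equation}
Now $\P^*(Z_n\ge1)\to1/2=\N_{1/2}(\X_1\ne0)$. By Proposition \ref{prop:lower}, the left-hand side of \eqref{maxstar} tends to $1/2$ as $y\to-\infty$. Hence $c'>0$ and $\N_{1/2}(\cD\neq0)=1/2$. On $\{\X_1=0\}$, the process almost surely dies strictly before time $1$, so $\cD=0$. It follows that $\cD\ne0$ almost surely on $\{\X_1\ne0\}$. This completes the proof of Theorem \ref{thm:chaos}.

Multiplying \eqref{maxstar} by $2$ gives the same identity for $\P(\,\cdot\mid Z_n\ge1)$ and $\N_1$. By \eqref{eta}, Theorem \ref{thm:max} follows with $c_*=e^{c_0}c'$.
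\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Since $\P^*(Z_n\ge1)\to\N_{1/2}(\X_1\neq0)$, both \eqref{inv} and \eqref{key} remain true for $\P(\,\cdot\mid Z_n\ge1)$ and $\N_1$. By \eqref{tight}, the point processes $\sum_x\delta_{(x/\sqrt n,\eta(x))}$ are tight, and above any given height none of their atoms escapes to infinity. Let $\cE$ be a subsequential limit, taken jointly with $(\X_t)_{t\in\mathbb T}$. Suppose that the rectangles in \eqref{key} are chosen so that, almost surely, no atom of $\cE$ lies over their boundaries. This excludes only countably many coordinates. Then
\begin{equation}\label{laplace}
\mathbb E\Big[\prod_l\ \prod_{(x,h)\in\cE,\ x\in B_l}\big(1-\theta_l(h+y)\big)\ \Big|\ (\X_t)_{t\in\mathbb T}\Big]=\exp\Big(-e^y\sum_lc(\theta_l)\cD(B_l)\Big).
\end{equation}
For a regular conditional law, this holds for all $y$ at once, by continuity.

Take $B_1=\R^2$, and let $\cE^0$ be the point process of the heights in $\cE$, shifted by $-\log\cD(\R^2)$. Since $\cD$ is a function of $(\X_t)_{t\in\mathbb T}$, we obtain
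\[
\mathbb E\prod_{h\in\cE^0}\big(1-\theta(h+y)\big)=\exp\big(-e^yc(\theta)\big),\qquad\theta\in\Theta,\ y\in\R.
\]
Thus, whenever $e^{y_1}+e^{y_2}=1$, the union of two independent copies of $\cE^0$ shifted by $y_1$ and $y_2$ has the law of $\cE^0$. By \cite[Corollary 3.2]{Mai13}, a nonzero point process with this property is a Poisson process with intensity proportional to $e^{-h}\mathrm dh$, decorated by independent copies of a point process $\mathcal C$ whose largest atom is $0$. By \eqref{maxstar}, the constant of proportionality is $c'$. In other words,
\[
c(\theta)=c'\int_\R e^{-h}\,\mathbb E\Big[1-\prod_{h'\in\mathcal C}\big(1-\theta(h+h')\big)\Big]\d h.
\]
The right-hand side of \eqref{laplace} is therefore the generating functional of a Poisson process of intensity $c'\cD(\mathrm dx)\otimes e^{-h}\mathrm dh$, decorated in height by $\mathcal C$. These functionals determine the conditional law of $\cE$, so the whole sequence converges. The convergence of $\cE_n$ follows from \eqref{eta}.

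Given $\X$, the Poisson process has a unique highest atom, whose position has law $\cD/\cD(\R^2)$. All the atoms of maximal height in the limit share this position. Together with \eqref{tight}, this proves the statement about $x_n^*$.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:rw}]
For $\xi\in[-\pi,\pi]^2$ and $\|v\|\le1$, the characteristic function of $\nu$ satisfies
\[
|\hat\nu(\xi+\mathrm iv)|\le1-c\|\xi\|^2+C\big(\|\xi\|\|v\|+\|v\|^2\big)\le\exp\big(-c'\|\xi\|^2+C'\|v\|^2\big).
\]
In the Fourier inversion formula for $P_t(x)$, shift the contour by $\mathrm iv$, with $v$ parallel to $x$ and $\|v\|=(t+1)^{-1/2}$. This produces the factor $e^{-\|x\|/\sqrt{t+1}}$. Each difference multiplies the integrand by $O(\|\xi\|+\|v\|)$. The first claim follows.

Note that $K_t(x-v)\le e^{\|v\|/\sqrt{t+1}}K_t(x)$. If $4(s+1)\ge t+1$, then $K_s\le4K_t$ and $P_{t-s}*K_t\le CK_t$, which gives the other two claims. Otherwise $t-s+1\asymp t+1$, and the first claim yields $P_{t-s}\le CK_t$ and
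\[
|P_{t-s}(x-v)-P_{t-s}(x)|\le\frac{C\|v\|}{\sqrt{t+1}}\exp\Big(\frac{\|v\|}{2\sqrt{s+1}}\Big)K_t(x).
\]
It remains to multiply by $K_s(v)$ and sum over $v$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
Let $u_s:=v_s-P_1*v_{s-1}\ge0$ and $\bar u_s:=\sum_xu_s(x)=m_s-m_{s-1}$. Then
\begin{equation}\label{duhamel}
r_t:=v_t-m_tP_t=\sum_{s=1}^tP_{t-s}*(u_s-\bar u_sP_s).
\end{equation}
Choose $C_1$ such that $2P_s\le C_1K_s$ for all $s$. Suppose that $v_s\le C_1m_sK_s$ for all $s<t$. If $m_t$ is small, then $u_s\le Cm_t^2K_s/s$ for $1\le s\le t$. Each function $u_s-\bar u_sP_s$ has zero sum, so Lemma \ref{lem:rw} gives
\[
|r_t|\le Cm_t^2K_t\sum_{s=1}^t\frac1s\sqrt{\frac st}\le Cm_t^2K_t.
\]
For large $q_*$ this implies $v_t\le C_1m_tK_t$, and \eqref{flow1} follows by induction.

We now go one order further. For $1\le s\le t$ we have $m_t-m_{s-1}\le Cm_t^2(1+\log(t/s))$. With \eqref{flow1}, this gives
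\[
u_s=\frac{\sigma^2}2m_t^2P_s^2+O\Big(m_t^3\Big(1+\log\frac ts\Big)\frac{K_s}s\Big).
\]
Insert this in \eqref{duhamel} and apply Lemma \ref{lem:rw} to the error term. We obtain
\[
(P_{t+2}*r_t)(0)=\frac{\sigma^2}2m_t^2\,\Sigma_t+O\Big(\frac{m_t^3}{t+1}\Big),\qquad
\Sigma_t:=\sum_{s=1}^t\Big[(P_{2t+2-s}*P_s^2)(0)-P_{2s}(0)P_{2t+2}(0)\Big].
\]
By Lemma \ref{lem:rw}, the terms with $s\le\sqrt t$ contribute $O(t^{-5/4})$ to $\Sigma_t$. For the other terms we use the local limit theorem, and we replace lattice sums of Gaussian functions by integrals using Poisson summation. Put $a:=5/(4\pi)$, so that $\alpha=\sigma^2a/4$ and $p_s^2=\frac a{2s}p_{s/2}$. The term of index $s$ equals
\[
\frac{a^2}{2s}\Big(\frac1{2t-s/2}-\frac1{2t}\Big)+O\Big(\frac1{s^2t}\Big)=\frac{a^2}{4t(4t-s)}+O\Big(\frac1{s^2t}\Big).
\]
Summing over $s$ gives
\[
\Sigma_t=\frac{a^2\log(4/3)}{4(t+1)}+O\big((t+1)^{-5/4}\big).
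\]

Since $P_1*v_t=m_tP_{t+1}+P_1*r_t$, the expansion of $\psi$ yields
\begin{align*}
m_{t+1}-m_t&=\frac{\sigma^2}2m_t^2P_{2t+2}(0)+\sigma^2m_t(P_{t+2}*r_t)(0)+O\Big(\frac{m_t^4}{t+1}+\frac{m_t^3}{(t+1)^2}\Big)\\
&=\frac{\sigma^2}2m_t^2P_{2t+2}(0)+\frac{b\,\alpha^2m_t^3}{t+1}+O\Big(\frac{m_t^4}{t+1}+\frac{m_t^3}{(t+1)^{5/4}}\Big).
\end{align*}
Divide by $\alpha m_tm_{t+1}=\alpha m_t^2(1+O(m_t/(t+1)))$. With $\varrho_t:=q(t)^{-2}(t+1)^{-1}+q(t)^{-1}(t+1)^{-5/4}$, we get
\[
q(t)-q(t+1)=\frac{\sigma^2}{2\alpha}P_{2t+2}(0)+\frac b{(t+1)\,q(t)}+O(\varrho_t).
\]
As $\frac{\sigma^2}{2\alpha}P_{2t+2}(0)=(t+1)^{-1}+O((t+1)^{-2})$, this proves \eqref{flow2}. Since $F'(q)=1-b/q$, it also gives
\[
F(q(t))-F(q(t+1))=\frac{\sigma^2}{2\alpha}P_{2t+2}(0)+O(\varrho_t).
\]
Finally, \eqref{flow2} shows that $q(s)^{-2}(s+1)^{-1}\le C(1/q(s+1)-1/q(s))$. Hence $\sum_{s<t}\varrho_s\le C/q(t)$, and \eqref{flow3} follows by summation.
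\end{proof}

\begin{thebibliography}{DRSV14}\small

\bibitem[Abe18]{Abe18} Y.~Abe. Extremes of local times for simple random walks on symmetric trees. \emph{Electron. J. Probab.} 23, 2018.

\bibitem[AB25]{AB25} Y.~Abe and M.~Biskup. Extremal process of the local time of simple random walk on a regular tree. arXiv:2506.09592.

\bibitem[A\"id13]{Aid13} E.~A\"id\'ekon. Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41:1362--1426, 2013.

\bibitem[AGG89]{AGG89} R.~Arratia, L.~Goldstein and L.~Gordon. Two moments suffice for Poisson approximations: the Chen--Stein method. \emph{Ann. Probab.} 17:9--25, 1989.

\bibitem[BCL26]{BCL26} T.~Bai, X.~Chen and S.~Lin. Critical branching random walks on $\Z^2$: local survival probabilities and Yaglom limit theorems. arXiv:2609.15538.

\bibitem[BHJ23]{BHJ23} N.~Berestycki, T.~Hutchcroft and A.~Jego. Thick points of 4D critical branching Brownian motion. arXiv:2312.00711.

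\bibitem[BL21]{BL21} M.~Biskup and O.~Louidor. A limit law for the most favorite point of simple random walk on a regular tree. arXiv:2111.09513.

\bibitem[BLM13]{BLM13} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem[Bra78]{Bra78} M.~Bramson. Maximal displacement of branching Brownian motion. \emph{Comm. Pure Appl. Math.} 31:531--581, 1978.

\bibitem[BDZ16]{BDZ16} M.~Bramson, J.~Ding and O.~Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69:62--123, 2016.

\bibitem[DPRZ01]{DPRZ01} A.~Dembo, Y.~Peres, J.~Rosen and O.~Zeitouni. Thick points for planar Brownian motion and the Erd\H os--Taylor conjecture on random walk. \emph{Acta Math.} 186:239--270, 2001.

\bibitem[DRZ26]{DRZ26} A.~Dembo, J.~Rosen and O.~Zeitouni. Limit law for Brownian cover time of the two dimensional torus. arXiv:2610.03555.

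\bibitem[DRSV14]{DRSV14} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas. Critical Gaussian multiplicative chaos: convergence of the derivative martingale. \emph{Ann. Probab.} 42:1769--1808, 2014.

\bibitem[Jeg21]{Jeg21} A.~Jego. Critical Brownian multiplicative chaos. \emph{Probab. Theory Related Fields} 180, 2021. arXiv:2005.14610.

\bibitem[Kle97]{Kle97} A.~Klenke. Multiple scale analysis of clusters in spatial branching models. \emph{Ann. Probab.} 25:1670--1711, 1997.

\bibitem[LS87]{LS87} S.~P.~Lalley and T.~Sellke. A conditional limit theorem for the frontier of a branching Brownian motion. \emph{Ann. Probab.} 15:1052--1061, 1987.

\bibitem[LS15]{LS15} S.~P.~Lalley and Y.~Shao. On the maximal displacement of critical branching random walk. \emph{Probab. Theory Related Fields} 162, 2015. arXiv:1212.2933.

\bibitem[LZ11]{LZ11} S.~P.~Lalley and X.~Zheng. Occupation statistics of critical branching random walks in two or higher dimensions. \emph{Ann. Probab.} 39:327--368, 2011.

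\bibitem[LL10]{LL10} G.~F.~Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem[LS26]{LS26} O.~Louidor and S.~Saglietti. A limit in law for the cover time and last visited vertex of wired planar domains. arXiv:2602.21277.

\bibitem[Mai13]{Mai13} P.~Maillard. A note on stable point processes occurring in branching Brownian motion. \emph{Electron. Commun. Probab.} 18, 2013. arXiv:1102.1888.

\bibitem[Per02]{Per02} E.~Perkins. Dawson--Watanabe superprocesses and measure-valued diffusions. In \emph{Lectures on Probability Theory and Statistics (Saint-Flour, 1999)}, Lecture Notes in Math.~1781. Springer, 2002.

\bibitem[Ros23]{Ros23} J.~Rosen. Tightness for thick points in two dimensions. \emph{Electron. J. Probab.} 28:1--45, 2023.

\bibitem[Win02]{Win02} A.~Winter. Multiple scale analysis of spatial branching processes under the Palm distribution. \emph{Electron. J. Probab.} 7, paper 13, 2002.

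\bibitem[Zho26]{Zho26} Y.~Zhou. A limit law for the cover time of the two-dimensional discrete torus. arXiv:2610.01852.

\end{thebibliography}

\end{document}
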